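\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\title[Parking with departures and linear probing]{Parking with departures, and the costs of linear probing in equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Keys are inserted in a hash table by linear probing and deleted at random, forever, and no key is ever moved. The blocks of occupied cells then merge and split until they reach an equilibrium. At load $1-1/x$, we show that the mean cost of an insertion, or of a successful search, is $\Theta(x\log^{3/2}x)$ in this equilibrium. The mean cost of an unsuccessful search, when only the necessary tombstones are kept, is $\exp(\Theta(\log^{7/2}x))$. This answers a question of Sanders.
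\end{abstract}

\maketitle

\section{Introduction, models and results}

Many programs keep pointers into a hash table, and so require that a key stay in the same cell from its insertion to its deletion. With linear probing, the obvious way to achieve this is to vacate the cell of a deleted key and leave it to later insertions. The table then depends on its whole history, and the classical analysis \cite[Section 6.4]{Kn} no longer applies. Sanders \cite{Sa} observed experimentally that the search costs nevertheless remain bounded, although unsuccessful searches become very slow at high loads. He asked for an analysis, and proposed the case in which deletions pick random keys and insertions bring new ones. We treat this case in the language of parking.

\subsection{The parking process with departures}
Fix a load $\alpha\in(0,1)$, and set $\eps=1-\alpha$ and $x=1/\eps$. A \emph{street} has places $1,2,3,\dots$ Each place carries two Poisson processes on the time axis $\mathbb R$: \emph{arrivals}, with rate $\alpha$, and \emph{signals}, with rate $1$. All these processes are independent.
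\begin{itemize}
\item At an arrival at $y$, a new car (a key) with \emph{home} $y$ tries $y,y+1,\dots$ and parks at the first empty place. It is said to \emph{pass} the occupied places that it tries.
\item At a signal at $y$, the car parked at $y$ leaves. If $y$ is empty, the signal is \emph{wasted}.
\end{itemize}
Thus the cars stay for independent exponential times with mean $1$. The occupation of the places $1,\dots,z$ is a finite Markov chain, unaffected by what happens beyond $z$. It describes a table with $z$ homes and an overflow area in place of wrap-around, as in the pseudocode of \cite{Sa}. Almost surely there are arbitrarily early time intervals in which each of these places receives a signal and none receives an arrival. Their occupation at any time is therefore a function of their Poisson processes, and it is stationary. We always work in this equilibrium.

We also consider the \emph{roundabout}, with $n$ places on a circle and exactly $m=\alpha n$ cars. At each operation a uniformly chosen car leaves, and then a new car with a uniform home arrives. The set of occupied places is an irreducible Markov chain, which we take to be stationary.

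As in Chassaing and Marchand \cite{CM}, a \emph{block} is an empty place together with the occupied places immediately before it. An arrival merges the block containing its home with the next block, and a departure splits a block in two. Without departures, the block sizes form an additive Marcus--Lushnikov process \cite[Section 2.2]{CM}.

\subsection{Analysis of the costs}
Let $D_z$ be the number of places passed by a car arriving with home $z$. Inserting a key known to be new takes $D_z+1$ probes, and so does each later successful search for that key.

An empty place that was passed by a car still present must carry a \emph{tombstone}, so that searches go on beyond it. Sanders's algorithm keeps these tombstones and no others. Call a place \emph{free} if no car that is present has tried it. An unsuccessful search from $z$ stops at the first free place, and we let $U_z$ be the number of places that it examines.

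In a table that has only been filled, an insertion and an unsuccessful search both take about $(1+x^2)/2$ probes \cite{Kn}. With deletions and no moves, much less is known. Larson \cite{La} treated uniform probing under random deletions. For linear probing, \cite{Tiny} reports that no bound is known, and \cite{FKK} lists even boundedness in terms of $x$ as open. Krapivin, Kuszmaul and Wang \cite{KKW} obtain the cost $O(x\log x)$ for filling a table without moves, by changing the insertion rule.

The closest results concern tables that are \emph{rebuilt} periodically. Bender, Kuszmaul and Kuszmaul \cite{BKK} discovered that tombstones lower the amortized insertion cost of ordered linear probing to $x(\log x)^{O(1)}$. Braverman and Kuszmaul \cite{BK} showed that this cost is $\Theta(x\log^{3/2}x)$, and gave an average-case version for unordered tables. A rebuild moves the keys and restores a known distribution of the empty cells. In our setting that distribution is the unknown.

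Throughout, $c$ and $C$ are positive absolute constants whose values may change, and $\log$ is the natural logarithm.

\subsubsection*{Insertions and successful searches}

\begin{theo}\label{th:street}
For every $\alpha\in(0,1)$, the sequence $\E D_z$ increases to a limit $\bar D\le Cx\log^{3/2}(2x)$. If $\alpha\ge1/2$, then $\bar D\ge cx\log^{3/2}(2x)$.
\end{theo}

The same holds for a circular table with a fixed number of keys.

\begin{theo}\label{th:circle}
On the roundabout, with $\alpha\ge1/2$ and $n\ge Cx^4$, the number $D$ of places passed by a new car satisfies
\[
cx\log^{3/2}(2x)\le\E D\le Cx\log^{3/2}(2x).
\]
\end{theo}

At load $\alpha$, the block containing a given place has mean size $x^2$ in the additive Marcus--Lushnikov process, as the table grows \cite[Section 3.1]{CM}. Departures reduce this mean by almost a factor $x$.

\begin{coro}\label{co:block}
For $\alpha\ge1/2$, the mean size of the block containing $z$ tends to $2\bar D+1=\Theta(x\log^{3/2}(2x))$ as $z\to\infty$.
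\end{coro}

\subsubsection*{Unsuccessful searches}
Here the effect of departures is the opposite. The cost is bounded at every load, as the experiments suggested, but it grows faster than any power of $x$.

\begin{theo}\label{th:miss}
For every $\alpha\in(0,1)$ and every $z$,
\[
\E U_z\le\exp\big(C\log^{7/2}(2x)\big).
\]
If $\alpha\ge1/2$, then
\[
\liminf_{z\to\infty}\E U_z\ge\exp\big(c\log^{7/2}(2x)\big).
\]
\end{theo}

\subsection{Scales of the equilibrium}
As in the treatment of merging costs in \cite{CM}, the home of a car selects a size-biased block, so a cumulated cost can be replaced by its compensator, which is a functional of the blocks. Lemma \ref{le:comp} gives a similar relation: the mean size-biased block is read from the number of cars that pass one fixed place, the \emph{flux}. We do not have the exchangeability of blocks used in \cite{CM}, and we estimate the flux directly.

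The flux is governed by the largest excess of arrivals over signals under a monotone staircase. The link between tombstones and such paths is due to \cite{BKK}, and the lower bound in Theorem \ref{th:street} follows the reasoning of \cite{BKK,BK}. Informally, the exponents arise as follows.
\begin{itemize}
\item On $L$ places and in a unit of time, the best staircase gains about $\sqrt L\log^{3/4}L$, while about $L/x$ places are empty. These balance at $L\approx x^2\log^{3/2}x$, where the flux is $x\log^{3/2}x$.
\item For a place to be free, this gain must be cancelled at each of about $\log x$ dyadic scales, during each of about $\log x$ units of time. Each cancellation has probability $\exp(-\Theta(\log^{3/2}x))$, whence the exponent $1+1+\frac32$.
\end{itemize}
What makes this rigorous without rebuilds is an inequality, Proposition \ref{pr:step}, by which any shortage of empty places is halved in a fixed time, up to an error that does not depend on the history.

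Section \ref{se:flux} relates the blocks to the flux, and the flux to staircases. Section \ref{se:step} proves the inequality just mentioned. Theorems \ref{th:street} and \ref{th:circle} are deduced in Section \ref{se:insert}, and Theorem \ref{th:miss} in Section \ref{se:miss}.

\section{Two descriptions of the flux}\label{se:flux}

Fix a place $z$ of the street. For $0\le i<z$, \emph{column} $i$ is the place $z-i$. A \emph{step} is a time interval of length $\tau=1/4$; when we describe a single step we call it $(0,\tau]$.

Let $A_s(i)$, $S_s(i)$ and $W_s(i)$ count the arrivals, the signals and the wasted signals in column $i$ during $(0,s]$. Let $J_s(i)$ count the cars that pass column $i$ during $(0,s]$, with $J_s(z)=0$, and put $J=J_\tau(0)$. Finally, let $v_s(i)$ be the indicator that column $i$ is empty at time $s$, and put $V_s(L)=\sum_{i<L}v_s(i)$.

The number of cars that park in column $i$ during $(0,s]$ is $J_s(i+1)+A_s(i)-J_s(i)$, and the number that leave it is $S_s(i)-W_s(i)$. Hence
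\begin{equation}\label{eq:bal}
J_s(i)=J_s(i+1)+A_s(i)-S_s(i)+W_s(i)-v_0(i)+v_s(i).
\end{equation}

\subsection{Size-biased blocks}
Let $R_z$ be the number of consecutive occupied places ending at $z$, with $R_z=0$ if $z$ is empty.

\begin{lemm}\label{le:comp}
We have $\E J=\alpha\tau\,\E R_z$. The sequences $\E R_z$ and $\E D_z$ increase to the same limit $\bar D\le\infty$. If $\bar D<\infty$, the probability that $z$ is empty tends to $\eps$.
\end{lemm}

\begin{proof}
A car passes $z$ exactly when its home is one of the $R_z$ places of the run. So $J_s(0)$ has intensity $\alpha R_z$, which gives the first claim.

Inclusion between sets of occupied places is preserved by common arrivals and common signals, and by extra arrivals in the larger set. The places $2,3,\dots$ form a street with extra arrivals, coming from place $1$. Consequently the probability $p_r(z)$ that $z,\dots,z+r-1$ are all occupied increases with $z$. The second claim follows by monotone convergence, since
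\[
\E D_z=\sum_{r\ge1}p_r(z),\qquad \E R_z=\sum_{r=1}^zp_r(z-r+1).
\]
Taking expectations in \eqref{eq:bal}, we find that $z$ is empty with probability $\eps+\alpha(\E R_z-\E R_{z-1})$.
\end{proof}

\subsection{Staircases}
A \emph{staircase} of width $L\le z$ is a sequence $\mathbf s$ of times $\tau\ge s_0\ge\dots\ge s_{L-1}\ge0$. Its \emph{surplus} is
\[
\sigma(\mathbf s)=\sum_{i<L}\big(A_{s_i}(i)-S_{s_i}(i)\big).
\]
We write $G(L)$ for the largest surplus of a staircase of width $L$.

\begin{lemm}\label{le:stair}
Let $0\le L\le z$.
\begin{itemize}
\item[(i)] We have $J\ge G(L)-V_0(L)$.
\item[(ii)] There is a staircase $\mathbf s$ of some width $L'\in[L,z]$, with $s_i=\tau$ for $i<L$, such that
\begin{equation}\label{eq:lpp}
V_\tau(L)=V_0(L')-\sigma(\mathbf s)-\sum_{i<L'}W_{s_i}(i)+J.
\end{equation}
If $L=0$ and $J>0$, some column $i<L'$ has an arrival during the step.
\end{itemize}
\end{lemm}

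\begin{proof}
By \eqref{eq:bal}, for any staircase,
\[
J_{s_i}(i)\ge J_{s_i}(i+1)+A_{s_i}(i)-S_{s_i}(i)-v_0(i).
\]
Summing over $i$, and using that $J_s(i)$ increases with $s$, gives (i).

For (ii), put $s_i=\tau$ for $-1\le i<L$. Suppose that $s_{i-1}$ is defined, with $i\ge L$. If $J_{s_{i-1}}(i)=0$, stop and set $L'=i$. This happens at the latest for $i=z$. Otherwise, let $s_i$ be the last time in $(0,s_{i-1}]$ at which a car passes column $i$. Then $J_{s_{i-1}}(i)=J_{s_i}(i)$ and $v_{s_i}(i)=0$. Summing \eqref{eq:bal} at time $s_i$ over $i<L'$ gives \eqref{eq:lpp}.

When $L=0$, equation \eqref{eq:lpp} and $W\le S$ give $J\le\sum_{i<L'}A_{s_i}(i)$.
\end{proof}

\subsection{The size of the surplus}
We use two known results. The first is the up-right matching theorem, whose lower bound is due to Shor \cite{Sh}, and whose upper bound is due to Leighton and Shor \cite{LS} and to Rhee and Talagrand \cite{RT}. A \emph{lower set} of a rectangle is the region under the graph of a nonincreasing function. Put
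\[
g(L)=\sqrt L\,\log^{3/4}(2L).
\]

\begin{theo}[\cite{Sh,LS,RT}]\label{th:match}
Give independent fair signs to $N\ge1$ independent uniform points of a rectangle. Let $M_N$ be the largest sum of signs over a lower set. Then $cg(N)\le\E M_N\le Cg(N)$.
\end{theo}

In the references, $M_N$ appears as the number of plus points left unmatched by a maximum monotone matching. The two forms are equivalent by Hall's theorem.

The second result is a Bernstein inequality for Poisson functionals.

\begin{theo}[{Wu \cite[Proposition 3.1]{Wu}}]\label{th:wu}
Let $F$ be an integrable function of a Poisson process with intensity $\mu$. Suppose that adding a point at $p$ always changes $F$ by at most $f(p)$ in absolute value, where $f\le\beta$ and $\int f^2d\mu\le v$. Then each of $\Prob(F-\E F\ge u)$ and $\Prob(F-\E F\le-u)$ is at most $\exp(-u^2/(2v+\beta u))$.
\end{theo}

Given \emph{reference rates} $a_i\in[0,1]$, define
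\begin{gather*}
d(L)=\sum_{i<L}(1-a_i),\qquad
\Gamma(L)=\sup_{\mathbf s}\Big|\sigma(\mathbf s)+\sum_{i<L}(1-a_i)s_i\Big|,\\
\Omega(L)=\sum_{i<L}W_\tau(i)-2\int_0^\tau V_s(L)\,ds,
\end{gather*}
where the supremum is over the staircases of width $L$.

\begin{lemm}\label{le:noise}
Suppose that, during the step, the arrivals in each column $i<L$ have rate $a_i$. There is an absolute constant $C_1$ such that, for $w\ge C_1g(L)$,
\[
\Prob\big(\max(\Gamma(L),\Omega(L))\ge w\big)\le2\exp\Big(-\frac{w^2}{4L+2w}\Big).
\]
This also holds conditionally on the Poisson processes of the places to the left of these $L$ columns.
\end{lemm}

\begin{proof}
Give each point of column $i$ a uniform abscissa in $[i,i+1]$. Staircases become lower sets of $[0,L]\times[0,\tau]$.

Take a Poisson process of intensity at most $1$ on this rectangle, and consider the supremum over lower sets of the absolute value of its centred count. By Jensen's inequality, the mean of this supremum can only increase if we add an independent centred process. We may thus raise the intensity to $1$, and then subtract an independent copy. The mean is therefore at most $2\E M_N$, where $N$ is Poisson with mean $2\tau L$.

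Applying this to the arrivals and to the signals, we get $\E\Gamma(L)\le C_1g(L)/2$. Theorem \ref{th:wu}, with $\beta=1$, $v=L/2$ and $u=w/2$, gives the bound for $\Gamma(L)$.

The wasted signals in these columns have intensity $V_s(L)$. Hence
\[
\exp\Big(\sum_{i<L}W_t(i)-(e-1)\int_0^tV_s(L)\,ds\Big)
\]
is a martingale, and $\Prob(\Omega(L)\ge w)\le e^{-w}$. The processes to the left are independent of those in the $L$ columns, so both arguments survive the conditioning.
\end{proof}

\begin{lemm}\label{le:gain}
If the arrivals have rate $\alpha\ge1/2$ and $L\ge C$, then $\E G(L)\ge cg(L)-\eps L$.
\end{lemm}

\begin{proof}
Split the signals into two processes, with rates $\alpha$ and $\eps$. The second lowers the surplus by at most $\eps L$ on average. By Theorem \ref{th:match}, the best lower set for the arrivals and the first process has mean surplus at least $cg(L)$.

Let $f$ be the height function of this lower set, and replace the set by the staircase $s_i=f(i+1)$. The arrivals that are lost in column $i$ have times in $(f(i+1),f(i)]$. So the lost arrivals form a chain, with decreasing times and nondecreasing columns. The expected number of chains of $k$ arrivals is at most
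\[
\binom{L+k-1}{k}\frac{\tau^k}{k!}\le\Big(\frac{e^2(L+k)}{4k^2}\Big)^k,
\]
which is at most $2^{-k}$ for $k\ge10\sqrt L$. The mean loss is $O(\sqrt L)=o(g(L))$.
\end{proof}

\section{Analysis of the empty places over one step}\label{se:step}

Put $\delta=1/80$. Given reference rates, define the \emph{shortage} at time $t$ and the \emph{noise} of a step by
\[
b_t=\max_{0\le L\le z}\Big(\frac{d(L)}4-V_t(L)\Big),\qquad
\nu=\max_{0\le L\le z}\big(\max(\Gamma(L),\Omega(L))-\delta d(L)\big).
\]
Both are nonnegative, because of the term $L=0$. The next statement is deterministic. In particular, the reference rates need not be the true rates.

\begin{prop}\label{pr:step}
For any reference rates,
\begin{equation}\label{eq:step}
2b_\tau+J\le b_0+5\nu.
\end{equation}
Moreover, if no column $i<L_0$ has an arrival during the step, and $d(L_0)\ge16(b_0+5\nu)$, then $J=0$.
\end{prop}

\begin{proof}
Fix $L$, take $L'$ and $\mathbf s$ from Lemma \ref{le:stair}(ii), and put $\rho=\nu+\delta d(L')$. Then $\Gamma(L')\le\rho$ and $\Omega(L')\le\rho$. Since $s_i=\tau$ for $i<L$,
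\[
\sigma(\mathbf s)\le\rho-d(L)/4.
\]
Next, sum \eqref{eq:bal} over $i<L'$ at a common time $s$. Constant sequences are staircases, so
\[
V_s(L')\le V_0(L')+J+s\,d(L')+\rho.
\]
Integrating over $s$, we bound the wasted signals:
\[
\sum_{i<L'}W_\tau(i)\le\rho+\frac{V_0(L')+J+\rho}2+\frac{d(L')}{16}.
\]
Substituting both bounds in \eqref{eq:lpp} yields
\[
V_\tau(L)\ge\frac{V_0(L')+J}2+\frac{d(L)}4-\frac{d(L')}{16}-\frac{5\rho}2 .
\]
Now $V_0(L')\ge d(L')/4-b_0$ and $5\delta/2=1/32$. Therefore
\begin{equation}\label{eq:stepL}
2\Big(\frac{d(L)}4-V_\tau(L)\Big)+J+\frac{d(L')}{16}\le b_0+5\nu .
\end{equation}
The maximum over $L$ gives \eqref{eq:step}.

For the last claim, take $L=0$ and suppose that $J>0$. Lemma \ref{le:stair}(ii) forces $L'>L_0$, and then \eqref{eq:stepL} gives $J\le0$, a contradiction.
\end{proof}

For the true rates $a_i=\alpha$, so that $d(L)=\eps L$, we write $b^\circ$, $\nu^\circ$ and $\Gamma^\circ$.

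\begin{lemm}\label{le:tail}
Let $u_0=C_0x\log^{3/2}(2x)$, with $C_0$ a large absolute constant. Uniformly in $z$,
\begin{align}
\Prob(\nu^\circ\ge u)&\le e^{-c\eps u} &&\text{for }u\ge u_0,\label{eq:nu}\\
\Prob(b_0^\circ\ge u)&\le2e^{-c\eps u} &&\text{for }u\ge10u_0,\label{eq:b}\\
\Prob(R_z\ge r)&\le2e^{-c\eps^2r} &&\text{for }r\ge40xu_0.\label{eq:run}
\end{align}
\end{lemm}

\begin{proof}
For $C_0$ large, $C_1g(L)\le u_0+\delta\eps L$ for all $L$. Apply Lemma \ref{le:noise} with $w=u+\delta\eps L$. As $L\le xw/\delta$, the resulting bound is at most $2e^{-c\eps w}$. Its sum over $L\ge1$ is at most $Cx^2e^{-c\eps u}$. Since $\eps u\ge C_0\log^{3/2}(2x)$, the factor $Cx^2$ is absorbed by halving $c$. This proves \eqref{eq:nu}.

It follows that $\E e^{\theta\nu^\circ}\le2e^{\theta u_0}$ for some $\theta=c\eps$. Let $\nu^\circ_k$ be the noise of the $k$th step before time $0$. Since $b_t^\circ\le z$ at all times, iterating \eqref{eq:step} gives
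\[
b_0^\circ\le5\sum_{k\ge1}2^{-k}\nu_k^\circ.
\]
By convexity, $\E e^{\theta b_0^\circ/5}\le2e^{\theta u_0}$, and \eqref{eq:b} follows. Finally, $R_z\ge r$ implies $V_0(r)=0$, and so $b_0^\circ\ge\eps r/4$.
\end{proof}

\section{Analysis of the cost of an insertion}\label{se:insert}

\subsection{The street}

\begin{proof}[Proof of Theorem \ref{th:street} and Corollary \ref{co:block}]
By stationarity, $\E b_\tau^\circ=\E b_0^\circ<\infty$. So \eqref{eq:step} and \eqref{eq:nu} give
\[
\E J\le5\E\nu^\circ\le Cx\log^{3/2}(2x).
\]
For $\alpha\ge1/2$, the upper bound follows from Lemma \ref{le:comp}. For smaller loads it follows by monotonicity in the arrival rate. In particular, every car parks, almost surely.

For the lower bound, take expectations in Lemma \ref{le:stair}(i), and let $z\to\infty$. By Lemmas \ref{le:comp} and \ref{le:gain},
\[
\alpha\tau\bar D\ge cg(L)-2\eps L\qquad(L\ge C).
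\]
Choose $L=\lceil\kappa x^2\log^{3/2}x\rceil$, with $\kappa$ a small constant. For large $x$, the right-hand side is at least $(c\sqrt\kappa-3\kappa)x\log^{3/2}x$, as required. For bounded $x$, it suffices to note that $\bar D\ge\alpha$.

The block containing $z$ has size $R_{z-1}+D_z+1$, which gives the corollary.
\end{proof}

\subsection{The roundabout}

\begin{proof}[Proof of Theorem \ref{th:circle}]
Put signals of rate $1$ at each place, and give each signal an independent uniform \emph{label}. A signal at an occupied place removes the car, and at once brings a new car whose home is the label. Operations occur at the constant rate $m$, so this process has the required stationary law. By rotation invariance, $\E J=\alpha\tau\E D$.

The columns are now $0,\dots,n-1$, column $n$ is column $0$, and \eqref{eq:bal} still holds. In the definitions of $b_t$ and $\nu$ we use $a_i=\alpha$ and $0\le L\le n$.

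\subsubsection*{The upper bound}
The arrivals form a Poisson process with rate $\alpha$ at each place, but they are not independent of the signals. We therefore let $\Gamma(L)$ be the sum of two suprema, one for the centred arrivals and one for the centred signals. The proof of Lemma \ref{le:noise} applies to each of them, so \eqref{eq:nu} remains true with other constants.

Run the construction of Lemma \ref{le:stair}(ii), stopping at $L'=n$ at the latest. If it stops because the flux vanishes, we obtain \eqref{eq:stepL} as before. Otherwise it \emph{wraps}: we have $L'=n$, and \eqref{eq:lpp} holds with $J$ replaced by $J-J_{s_{n-1}}(0)\ge0$. In this case we use $V_s(n)=\eps n$. With $\rho=\nu+\delta\eps n$, it gives
\[
V_\tau(L)\ge\eps n-\Big(\rho-\frac{\eps L}4\Big)-\Big(\rho+\frac{\eps n}2\Big)\ge\frac{\eps L}4+\frac{\eps n}4-2\nu .
\]

Suppose first that $\nu<\eps n/8$. Then wrapping implies $V_\tau(L)>\eps L/4$. So it does not occur for an $L$ that attains the maximum in $b_\tau$, and \eqref{eq:step} holds.

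If instead $\nu\ge\eps n/8$, then $b_\tau\le\eps n/4\le2\nu$. Also, $J$ is at most the number of arrivals, which is at most $n+\nu\le9x\nu$. In all cases,
\[
2b_\tau+J\le b_0+5\nu+13x\nu\mathbf 1_{\{\nu\ge\eps n/8\}}.
\]
For $n\ge Cx^4$, the last term has mean at most $1$, by \eqref{eq:nu}. We conclude as on the street.

\subsubsection*{The lower bound}
Lemma \ref{le:stair}(i) is unchanged, and $\E V_0(L)=\eps L$. Let $L\le n/x$. Consider the signals that occur outside the first $L$ columns and whose labels fall inside them. These labels form a Poisson process with rate $1-L/n\ge\alpha$ in each column, independent of the signals in these columns. They are all arrivals, except those that come from wasted signals, whose mean number is at most $\tau\eps L$.

Lemma \ref{le:gain} now gives $\E J\ge cg(L)-3\eps L$, and we choose $L$ as on the street. For bounded $x$, we use $\E D\ge(m-1)/n$.
\end{proof}

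\section{Asymptotics of the cost of an unsuccessful search}\label{se:miss}

We return to the street. Let $X_t(z)$ be the number of cars present at time $t$ that have passed $z$. If $z$ is free at time $t$, then $X_t(z)=0$.

\subsection{The lower bound}

\begin{prop}\label{pr:rare}
For $x\ge C$ and $z\ge x$, we have $\Prob(X_0(z)=0)\le\exp(-c\log^{7/2}x)$.
\end{prop}

\begin{proof}
Let $K=\lfloor(\log x)/10\rfloor$, and consider the steps that begin at the times $t_k=-k\tau$, for $1\le k\le K$. Let $\mathcal L$ be the set of powers of $2$ in $[\sqrt x,x]$. Then $N=K|\mathcal L|$ is of order $\log^2x$. Let $Y$ be the number of cars that pass $z$, at any time, and are present at some time of $[t_K,0]$.

\subsubsection*{Many cars pass}
List these $Y$ cars in order of appearance, beginning with those present at $t_K$. Whether a car enters the list is decided before its remaining stay is revealed. We may therefore assign the remaining stays, in the order of the list, from a sequence of independent exponential variables. If $X_0(z)=0$, each of these stays is at most $K\tau\le(\log x)/40$. Hence
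\begin{equation}\label{eq:Y}
\Prob\big(X_0(z)=0,\ Y>x^{1/4}\big)\le(1-x^{-1/40})^{x^{1/4}}\le e^{-x^{1/5}}.
\end{equation}

\subsubsection*{Few cars pass}
Let $H_k(L)$ be the number of cars present at $t_k$ whose homes lie in the first $L$ columns. Each of them is parked in these columns or has passed $z$, so
\[
V_{t_k}(L)\le L-H_k(L)+Y.
\]
Let $G_k(L)$ be the largest surplus in the step that begins at $t_k$. The flux in this step is at most $Y$. So Lemma \ref{le:stair}(i) gives
\[
G_k(L)\le2Y+L-H_k(L).
\]
We sum these inequalities, after normalization. Put
\[
\Phi=\sum_{k=1}^K\sum_{L\in\mathcal L}\frac{G_k(L)}{\sqrt L},\qquad
\Psi=\sum_{k=1}^K\sum_{L\in\mathcal L}\frac{H_k(L)}{\sqrt L}.
\]
We have $\E H_k(L)=\alpha L$ and $\eps\sqrt L\le1$. Thus $Y\le x^{1/4}$ implies
\[
\Phi\le3N+\E\Psi-\Psi.
\]
By Lemma \ref{le:gain}, $\E\Phi\ge4u$ for some $u=cN\log^{3/4}x$, and $u\ge3N$ when $x$ is large. Consequently
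\begin{equation}\label{eq:alt}
\Prob(Y\le x^{1/4})\le\Prob(\Phi\le\E\Phi-u)+\Prob(\Psi\le\E\Psi-u).
\end{equation}

Set $f(i)=\sum_{L\in\mathcal L,\,L>i}L^{-1/2}$. This vanishes for $i\ge x$, and is at most $4\max(i+1,\sqrt x)^{-1/2}$. So $f\le4x^{-1/4}$ and $\sum_if(i)^2\le C\log x$.

An additional arrival or signal in column $i$ changes $\Phi$ by at most $f(i)$. Theorem \ref{th:wu} applies with $v=CN$ and $\beta=4x^{-1/4}$, and bounds the first term of \eqref{eq:alt} by $\exp(-cu^2/N)$.

For the second term, note that the cars, with their homes, arrival times and stays, form a Poisson process. The variable $\Psi$ is the sum of a nonnegative function over this process. Its variance is
\[
\alpha\sum_if(i)^2\sum_{k,k'}e^{-\tau|k-k'|}\le CN.
\]
Campbell's formula and $e^{-y}\le1-y+y^2/2$, for $y\ge0$, show that the lower tail of such a sum is at most $\exp(-u^2/(2\operatorname{Var}\Psi))$.

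Since $u^2/N\ge c\log^{7/2}x$, the proposition follows from \eqref{eq:Y} and \eqref{eq:alt}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{th:miss}]
Let $q$ be the bound in Proposition \ref{pr:rare}. For $z\ge x$, we have $\Prob(U_z\le\ell)\le\ell q$, and so
\[
\E U_z\ge\sum_{\ell\ge0}(1-\ell q)_+\ge\frac1{2q}.
\]
For bounded $x$, it is enough that $\liminf\E U_z\ge1+\alpha$, which follows from Lemma \ref{le:comp}.
\end{proof}

\begin{rema}
This bound does not depend on how tombstones are managed. It applies to any search that may stop only at a place which no present key has passed.
\end{rema}

\subsection{The upper bound}
We exhibit a local event that makes a place free, except on a set of very small probability. Below, $\Lambda_0$ is a sufficiently large absolute constant.

\begin{prop}\label{pr:free}
Let $\Lambda\ge\Lambda_0x^8$ be an integer, and let $z\ge\Lambda$. There are events $E_z$ and $F_z$ with the following properties.
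\begin{itemize}
\item[(i)] On $E_z\cap F_z$, the place $z+1$ is free at time $0$.
\item[(ii)] $\Prob(F_z^c)\le e^{-\sqrt\Lambda}$.
\item[(iii)] The event $E_z$ is determined by the Poisson processes of the places up to $z+\Lambda$. Given those of the places up to $z-\Lambda$, its probability is at least $\exp(-C\log^{7/2}\Lambda)$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\lambda=\log\Lambda$, $K=\lceil8\lambda\rceil$ and $\nu_0=1000\lambda$. Fix an absolute constant $B$ with $\delta B\ge\max(2C_1,5)$. Take the reference rates $a_i=\alpha(1-\eta_i)$, where
\[
\eta_i=\min\Big(1,\frac{B\lambda^{3/4}}{\sqrt{i+1}}\Big)\quad(i<\Lambda),\qquad\eta_i=0\quad(i\ge\Lambda).
\]
The symbols $d$, $\Gamma$, $b$ and $\nu$ refer to these rates. We have $a_i=0$ for $i<L_0=\lfloor B^2\lambda^{3/2}\rfloor$, so that $d(L_0)=L_0$. Since $1-a_i\ge\eta_i$,
\begin{equation}\label{eq:d}
d(L)\ge\min\big(L,B\lambda^{3/4}\sqrt L\big)\qquad(L\le\Lambda).
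\end{equation}
Also, for $\Lambda_0$ large,
\begin{equation}\label{eq:eta}
\sum_i\eta_i\le2B\lambda^{3/4}\sqrt\Lambda\le\frac{\delta\eps\Lambda}2,\qquad\sum_i\eta_i^2\le C\lambda^{5/2}.
\end{equation}

Consider the $2K$ steps that precede time $0$. Let $E_z$ be the event that:
\begin{itemize}
\item[(a)] in each step, $\max(\Gamma(L),\Omega(L))\le\delta d(L)+\nu_0$ for all $L\le\Lambda$;
\item[(b)] during these steps there is no arrival at $z+1$, and none in the columns $i<L_0$;
\item[(c)] each place of $(z,z+\Lambda]$ receives a signal during the last $K$ steps.
\end{itemize}
Let $F_z$ be the event that:
\begin{itemize}
\item[(a$'$)] in each step, $\max(\Gamma^\circ(L),\Omega(L))\le\delta\eps L/2$ for all $L>\Lambda$;
\item[(b$'$)] $b^\circ\le\Lambda$ at the beginning of the first step;
\item[(c$'$)] no car present at time $0$, with home at most $z+1$, is parked beyond $z+\Lambda$.
\end{itemize}

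\subsubsection*{The place is free}
The quantities $\Gamma(L)$ and $\Gamma^\circ(L)$ differ by at most $\sum_i\eta_i$, and so do $b$ and $b^\circ$. By \eqref{eq:eta}, on $E_z\cap F_z$ we have $\nu\le\nu_0$ in every step, and initially $b\le2\Lambda$. From the end of the $K$th step on, \eqref{eq:step} gives
\[
b\le2^{-K}\cdot2\Lambda+5\nu_0\le1+5\nu_0
\]
at the beginning of each step. As $L_0\ge16(1+10\nu_0)$ for $\Lambda_0$ large, the second part of Proposition \ref{pr:step} shows that no car passes $z$ during the last $K$ steps.

By (b), a car that has tried $z+1$ must then have arrived before these $K$ steps. If it were present at time $0$, it would be parked in $(z,z+\Lambda]$ by (c$'$), which contradicts (c). This proves (i).

\subsubsection*{The exceptional event}
For $L>\Lambda$, we have $\delta\eps L/2\ge C_1g(L)$. By Lemma \ref{le:noise}, condition (a$'$) fails with probability at most $4K\sum_{L>\Lambda}e^{-c\eps^2L}$. Condition (b$'$) is covered by \eqref{eq:b}.

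A car that violates (c$'$) found all the places from its home to $z+\Lambda$ occupied. Since stays have mean $1$, the mean number of such cars is at most $\sum_{r\ge\Lambda}\Prob(R_{z+\Lambda}\ge r)$, to which \eqref{eq:run} applies. As $\eps^2\Lambda\ge\Lambda^{3/4}$, these three bounds give (ii).

\subsubsection*{The local event}
The measurability in (iii) is clear. Condition on the Poisson processes of the places up to $z-\Lambda$, and let $P$ be the conditional law. Let $Q$ be obtained from $P$ by changing the arrival rates during the $2K$ steps: the rate becomes $a_i$ in column $i<\Lambda$, and $0$ at $z+1$.

Under $Q$, condition (b) holds almost surely, and (c) fails with probability at most $\Lambda e^{-K/4}\le1/\Lambda$. For (a), we apply Lemma \ref{le:noise} with $w=\delta d(L)+\nu_0$, distinguishing the two cases in \eqref{eq:d}.
\begin{itemize}
\item If $d(L)\ge L$, then $w\ge C_1g(L)$ because $\nu_0$ is large, and
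\[
\frac{w^2}{4L+2w}\ge\frac w{4/\delta+2}\ge3\lambda.
\]
\item If $d(L)\ge B\lambda^{3/4}\sqrt L$, then $w\ge C_1g(L)$ by the choice of $B$, and
\[
\frac{w^2}{4L+2w}\ge\min\Big(\frac{w^2}{8L},\frac w4\Big)\ge3\lambda.
\]
\end{itemize}
So (a) fails with probability at most $4K\Lambda^{-2}$, and $Q(E_z)\ge1/2$.

Changing a Poisson rate from $\alpha$ to $\alpha(1-\eta)$ costs a relative entropy of $\alpha((1-\eta)\log(1-\eta)+\eta)\le\eta^2$ per unit of time. By \eqref{eq:eta}, the relative entropy of $Q$ with respect to $P$ satisfies
\[
\operatorname{Ent}(Q\,|\,P)\le2K\tau\Big(1+\sum_i\eta_i^2\Big)\le C\lambda^{7/2}.
\]
The standard inequality $Q(E_z)\log(1/P(E_z))\le\operatorname{Ent}(Q\,|\,P)+\log2$ completes the proof of (iii).
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{th:miss}]
Given $\ell$, let
\[
\Lambda=\lceil\Lambda_0x^8+9\log^2\ell\rceil,\qquad k=\lfloor\ell/(2\Lambda)\rfloor,
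\]
and put $z_j=z+(2j-1)\Lambda$ for $1\le j\le k$. If $U_z>\ell$, none of the places $z_j+1$ is free. Let $p$ be the lower bound in Proposition \ref{pr:free}(iii). Conditioning successively from left to right, we obtain
\[
\Prob(U_z>\ell)\le(1-p)^k+ke^{-\sqrt\Lambda}\le e^{-pk}+\ell^{-2}.
\]
Now $\log\Lambda\le C(\log(2x)+\log\log\ell)$ for $\ell\ge3$. So there is an absolute constant $C_2$ such that $\log\ell\ge C_2\log^{7/2}(2x)$ implies $p\ge\ell^{-1/4}$ and $\Lambda\le\ell^{1/4}$. For these values of $\ell$,
\[
\Prob(U_z>\ell)\le e^{-\sqrt\ell/4}+\ell^{-2}.
\]
Summing over $\ell$ gives $\E U_z\le\exp(C_2\log^{7/2}(2x))+C$.
\end{proof}

\section{Concluding remarks}

Under random deletions, a table that is never rebuilt inserts keys at the same order of cost as the rebuilt tables of \cite{BK}. The price of never moving a key is paid by the unsuccessful searches, and by any operation that includes one, such as an insertion that must first check for a duplicate.

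Our results have three limitations. We have not shown that $\bar D/(x\log^{3/2}x)$ or $\log\E U_z/\log^{7/2}x$ converge. Theorem \ref{th:miss} is proved for the street only, because its upper bound uses that a place has no influence on the places before it. Finally, Proposition \ref{pr:step} is useful because every occupied place is vacated at the same rate. It does not cover the other deletion rule tested in \cite{Sa}, in which the oldest key always leaves, and for which the successful searches were observed to be markedly slower.

\begin{thebibliography}{99}

\bibitem{Tiny} M.~A. Bender, A.~Conway, M.~Farach-Colton, W.~Kuszmaul and G.~Tagliavini, \emph{Tiny pointers}, SODA 2023; arXiv:2111.12800.

\bibitem{BKK} M.~A. Bender, B.~C. Kuszmaul and W.~Kuszmaul, \emph{Linear probing revisited: tombstones mark the death of primary clustering}, arXiv:2107.01250 (2021).

\bibitem{BK} M.~Braverman and W.~Kuszmaul, \emph{Tight analyses of ordered and unordered linear probing}, FOCS 2024; arXiv:2501.11582.

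\bibitem{CM} P.~Chassaing and R.~Marchand, \emph{Merging costs for the additive Marcus--Lushnikov process, and Union-Find algorithms}, arXiv preprint, June 2004.

\bibitem{FKK} M.~Farach-Colton, A.~Krapivin and W.~Kuszmaul, \emph{Optimal bounds for open addressing without reordering}, FOCS 2024; arXiv:2501.02305.

\bibitem{Kn} D.~E. Knuth, \emph{The Art of Computer Programming}, Vol.~3, 2nd ed., Addison-Wesley, 1998.

\bibitem{KKW} A.~Krapivin, W.~Kuszmaul and Y.~Wang, \emph{Linear probing with non-greedy insertions}, arXiv:2607.17494 (2026).

\bibitem{La} P.-\AA. Larson, \emph{Analysis of uniform hashing}, J. ACM \textbf{30} (1983), 805--819.

\bibitem{LS} T.~Leighton and P.~Shor, \emph{Tight bounds for minimax grid matching with applications to the average case analysis of algorithms}, Combinatorica \textbf{9} (1989), 161--187.

\bibitem{RT} W.~T. Rhee and M.~Talagrand, \emph{Exact bounds for the stochastic upward matching problem}, Trans. Amer. Math. Soc. \textbf{307} (1988), 109--125.

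\bibitem{Sa} P.~Sanders, \emph{Hashing with linear probing and referential integrity}, arXiv:1808.04602 (2018).

\bibitem{Sh} P.~W. Shor, \emph{The average-case analysis of some on-line algorithms for bin packing}, Combinatorica \textbf{6} (1986), 179--200.

\bibitem{Wu} L.~Wu, \emph{A new modified logarithmic Sobolev inequality for Poisson point processes and several applications}, Probab. Theory Related Fields \textbf{118} (2000), 427--438.

\end{thebibliography}

\end{document}
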